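\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\begin{document}

\title[Matter as a limit of black holes]{Derivation of the Einstein constraints with matter from vacuum data with many small black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study vacuum initial data for the Einstein equations which contain many small moving black holes, with total energy of order one. In every dimension $n\ge 3$, we prove that any smooth initial data set whose matter is compactly supported and satisfies the dominant energy condition, strictly at one point at least, is a limit of such vacuum data. Each hole is an exact boosted Schwarzschild black hole, the limiting distribution of the holes in phase space can be prescribed, and the data are left unchanged outside a given connected neighborhood of the matter. No assumption of symmetry, smallness, constant mean curvature or genericity is made. The proof rests on solving the constraint equations with weakly convergent sources, by means of solution operators originating from [Y. Mao, Z. Tao, arXiv:2210.09437].
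\end{abstract}

\keywords{Einstein constraint equations; Homogenization; Black hole lattices; Dominant energy condition; Einstein--Vlasov system}

\subjclass{83C05, 35B27, 83C57 (53C21, 35Q76)}

\maketitle

\section{Description of the problem}

\subsection{The constraint equations with matter}

Our aim is to identify the distributions of matter that can be imitated, on a Cauchy hypersurface, by a large number of small black holes in vacuum. The holes occupy a negligible volume, but their total energy is of order one, and so is the gravitational field that they create together.

Let $M$ be a smooth manifold of dimension $n\ge 3$. An initial data set on $M$ is a pair $\ga=(g,k)$, where $g$ is a Riemannian metric and $k$ is a symmetric $2$-tensor. Its energy and momentum densities are
\begin{equation}\label{DefPhi}
\Phi(\ga)=(\mu,J):=\Big(\tfrac12\big(R_g-|k|_g^2+(\tr_gk)^2\big)\,,\ \Div_g\big(k-(\tr_gk)g\big)\Big)\,.
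\end{equation}
We use units where $8\pi G=1$. On a hypersurface with future unit normal $\mathbf{n}$, the tensor $k$ is the tangential part of $-\nabla\mathbf{n}$. The data are said to be vacuum where $\Phi(\ga)=0$.

Throughout the paper, $U\subset M$ is a connected, relatively compact open set with smooth boundary. The case where $M$ is closed and $U=M$ is included. At the macroscopic level, the holes are described by a finite positive measure $f$ on $\{(x,v)\in T^*U:\ |v|_g\le 1\}$, which is the distribution of their energy in position and velocity. The limiting system is
\begin{equation}\label{Vlasov}
\int_U\big(N\mu+J(X)\big)\,d\vol_g=\int\big(N(x)+v(X(x))\big)f(dxdv)
\end{equation}
for all functions $N$ and vector fields $X$ of class $C^\infty_c(U)$. These are the constraint equations of the Einstein--Vlasov system. They imply the dominant energy condition $\mu\ge|J|_g$. Conversely, all data satisfying this condition solve (\ref{Vlasov}) for some $f$, for instance for the dust distribution $f=\mu\,d\vol_g\otimes\delta_{J/\mu}$.

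The idea of replacing continuous matter with discrete Schwarzschild masses goes back to Einstein and Straus \cite{ES} and to Lindquist and Wheeler \cite{LW}; see \cite{BCDKR} for a survey. The continuum limit has been studied by Korzy\'nski \cite{Kor} for the round $3$-sphere, and by Benko and Stavrov Allen \cite{BSA} for clouds of dust. These works deal with conformally flat data with $k=0$, for which the vacuum constraints reduce to a linear equation \cite{BL}. Expanding lattices of black holes have been constructed numerically in \cite{YANT}. For general data, the gluing theorems of Chru\'sciel, Corvino and Isenberg \cite{CCI} and of Hintz \cite{Hintz} insert a fixed number of bodies, which are either very far apart or of vanishing mass, so that no matter is left in the limit. Another way of producing matter from vacuum is by high frequency gravitational waves, which lead to massless particles \cite{Burnett,HL,Touati}.

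\medskip
We prove that every smooth solution of (\ref{Vlasov}) with matter compactly supported in $U$, and with $\mu>|J|_g$ at some point, is a limit of vacuum data with finitely many black holes (Theorem \ref{T-Main}). To our knowledge, this is the first result of this kind for general $g$ and $k$. It concerns initial data only: we prove nothing about the convergence of their time evolutions.

The next two subsections describe the microscopic model and the notion of convergence.

\subsection{The model of a single black hole}

We denote by $g_0$ the Euclidean metric, and set $\ga_0=(g_0,0)$. The linearization of $\Phi$ at $\ga_0$ is
$$
L_0(h,\kappa)=\Big(\tfrac12\partial_i\partial_j(h_{ij}-\delta_{ij}\tr h)\,,\ \partial_i(\kappa_{ij}-\delta_{ij}\tr\kappa)\Big)\,.
$$
In isotropic coordinates, the Schwarzschild metric with mass $m$ is
$$
-\Big(\frac{1-u}{1+u}\Big)^2dt^2+(1+u)^{\frac4{n-2}}|dx|^2\,,\qquad u=\frac{m}{2|x|^{n-2}}\,.
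$$
Let $w\in\R^n$ with $|w|<1$, and set $\Gamma=(1-|w|^2)^{-1/2}$ and $c_n=(n-1)|\mathbf{S}^{n-1}|$. Let $\Lambda_w$ be the linear map equal to $\Gamma I$ on $\R w$ and to $I$ on $w^\perp$. We denote by $\ga_{E,w}=(g_{E,w},k_{E,w})$ the data induced on the hypersurface
$$
t=-w\cdot x\,,\qquad x=\Lambda_wy\,,\qquad y\in\R^n\setminus\{0\}\,,\qquad\hbox{ with }m=\frac{E}{c_n\Gamma}\,.
$$
They describe a black hole with energy $E$ and velocity $w$.

\begin{Lem}\label{L-Sch}
a) For $E>0$, the data $\ga_{E,w}$ are smooth, vacuum and complete on $\R^n\setminus\{0\}$, and $g_{E,w}\ge g_0$. The horizon $\{u=1\}$ lies in $\{|y|^{n-2}<E\}$, and both its null expansions vanish.

\noindent
b) For $s>0$, one has $(g_{E,w}(sy),s\,k_{E,w}(sy))=\ga_{s^{2-n}E,w}(y)$ in components.

\noindent
c) On compact subsets of $\R^n\setminus\{0\}$, the data $\ga_{E,w}$ depend smoothly on $w$ and on small $E$ of either sign, with $\ga_{0,w}=\ga_0$. The derivative $\sigma_w:=\partial_E\ga_{E,w}|_{E=0}$ is locally integrable on $\R^n$, and
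\begin{equation}\label{PointSource}
L_0\sigma_w=(1,w)\delta_0\quad\hbox{ in }\mathcal{D}'(\R^n)\,.
\end{equation}
\end{Lem}

\begin{proof}
One has
$$
g_{E,w}=(1+u)^{\frac4{n-2}}|dx|^2-\Big(\frac{1-u}{1+u}\Big)^2(w\cdot dx)^2\,.
$$
For $E>0$, this is bounded below by $|dx|^2-(w\cdot dx)^2=|dy|^2$, and also by the complete metric $(1-|w|^2)(1+u)^{4/(n-2)}|dx|^2$. On the two exterior regions, the Kruskal coordinates have the form $\varrho(|x|)(\sinh at,\cosh at)$, where $a>0$ and $\varrho$ is a smooth function changing sign at $u=1$. Our hypersurface is therefore smooth and spacelike in the Kruskal spacetime, and $\{u=1\}$ is the bifurcation sphere. Since $|x|\ge|y|$ and $m<E$, this proves a). Statement b) and the smooth dependence in c) are read on the formulas.

The derivative of the spacetime metric with respect to $m$ at $m=0$ is
$$
2|x|^{2-n}\big(dt^2+\tfrac1{n-2}|dx|^2\big)\,.
$$
Its trace reversal $2\frac{n-1}{n-2}|x|^{2-n}dt^2$ is divergence free, so that its linearized Einstein tensor is $\mathbf{G}=c_n\delta_0(x)dt^2$. By the Gauss--Codazzi equations (applied after mollifying in $x$), the linearized densities on our hypersurface are $\mathbf{G}(\mathbf{n},\mathbf{n})$ and $-\mathbf{G}(\mathbf{n},\cdot)$, where $\mathbf{n}=\Gamma(\partial_t-w\cdot\partial_x)$. On that hypersurface $dt=-\Gamma w\cdot dy$ and $\delta_0(x)=\delta_0(y)/\Gamma$. These densities are therefore $c_n\Gamma(1,w)\delta_0(y)$, which gives (\ref{PointSource}).
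\end{proof}

\subsection{The model with many black holes}

A \emph{black hole configuration in $U$} is a smooth initial data set $\ga'$ on $M\setminus\{x_1,\ldots,x_I\}$ which is vacuum on $U\setminus\{x_1,\ldots,x_I\}$, together with charts
$$
\Theta_i:B(0,\rho_i)\to U\,,\qquad\Theta_i(0)=x_i\,,\qquad i=1,\ldots,I\,,
$$
with disjoint images, such that
$$
\Theta_i^*\ga'=\ga_{E_i,w_i}\,,\qquad 0<E_i<\rho_i^{n-2}\,,\quad|w_i|<1\,.
$$
The images of these charts are called the cavities. Each cavity contains a horizon, and the puncture behind that horizon is a complete end. The velocity of the $i$-th hole is the covector $v_i\in T^*_{x_i}M$ whose components in the chart $\Theta_i$ are $w_i$.

Let $\ga=(g,k)$ be smooth on $M$, and let $\nabla$ be the connection of $g$. A sequence of configurations $\ga_j=(g_j,k_j)$ is said to \emph{converge to $(\ga,f)$} if the following three conditions hold as $j\to\infty$. (The index $j$ is omitted from the parameters of the holes.)

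\smallskip
\noindent
(C1) The cavities are small, and the holes are much smaller than the cavities:
$$
\sum_i\rho_i^n\to 0\,,\qquad\max_i\frac{E_i}{\rho_i^{n-2}}\to 0\,,\qquad\max_i\|\Theta_i^*g-g_0\|_{C^1(B(0,\rho_i))}\to 0\,.
$$
(C2) On the complement $U_j$ of the cavities in $U$, for each $q<\infty$,
$$
\|g_j-g\|_{L^\infty(U_j)}+\|\nabla(g_j-g)\|_{L^q(U_j)}+\|k_j-k\|_{L^q(U_j)}\to 0\,.
$$
(C3) In the weak topology of measures on $T^*M$,
$$
\sum_iE_i\,\delta_{(x_i,v_i)}\to f\,.
$$

For speeds bounded away from $1$, the radius of the $i$-th horizon is comparable to $E_i^{1/(n-2)}$. Thus (C3) says that the total Newtonian capacity of the horizons is of order one. This is the critical scaling of Cioranescu and Murat \cite{CM} for perforated domains.

\section{Main results}

All the deformations constructed below are supported in $\overline U$. In the proofs we may therefore assume that $M$ is closed, by doubling a compact neighborhood of $\overline U$ and extending the data arbitrarily.

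We fix $p\in(n,\infty)$. Perturbations $z=(h,\kappa)$ of the data are measured in
$$
\cX=W^{2,p}\times W^{1,p}\qquad\hbox{ and }\qquad\cZ=C^1\times C^0\,,
$$
and the inclusion $\cX\subset\cZ$ is compact. A source is a pair made of a function and a $1$-form; sources are measured in $\cY=L^p$. We denote by $\cX_U$ and $\cY_U$ the subspaces of elements vanishing outside $\overline U$.

\subsection{The constraint equations with weakly convergent sources}

Let $\ga=(g,k)$ be smooth. If $g+h$ is a metric, let $b_h$ be the positive $g$-symmetric endomorphism of $TM$ such that $g+h=g(b_h\cdot,b_h\cdot)$. Define
\begin{equation}\label{DefPsi}
\Psi(z):=(\mu',J'\circ b_h^{-1})\,,\qquad\hbox{ where }(\mu',J')=\Phi(\ga+z)\,.
\end{equation}
Since $|J'\circ b_h^{-1}|_g=|J'|_{g+h}$, the speed of the matter of $\ga+z$ can be read on $\Psi(z)$ with the fixed metric $g$. This is a variant of the modified constraint operator of Corvino and Huang \cite{CH}.

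\begin{Prop}\label{P-Weak}
Let $O\subset U$ be open and nonempty. There is a finite dimensional space $\cE$ of sources of class $C^\infty_c(O)$ with the following property. Let $G_j\in C^\infty_c(U)$ be sources, and let $\Pi_j:\cE\to C^\infty_c(U)$ be linear maps, such that
$$
G_j\to 0\quad\hbox{ and }\quad\Pi_je\to e\quad\hbox{ weakly in }L^p\,,\hbox{ for each }e\in\cE\,.
$$
Then, for $j$ large enough, there exist a smooth $z_j\in\cX_U$ and $e_j\in\cE$ such that
$$
\Psi(z_j)=\Phi(\ga)+G_j+\Pi_je_j\,.
$$
Moreover $z_j$ is bounded in $\cX$, while $z_j\to 0$ in $\cZ$ and $e_j\to 0$.
\end{Prop}

In contrast with the local deformation theorems of \cite{CD,CH,CS}, the perturbation $G_j$ need not be small in the space where the equation is solved. This will allow us to gather the matter into small clumps of large density, separated by vacuum.

\subsection{Replacing a dense clump with black holes}

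Let $B=B(0,1)\subset\R^n$. Let $\cP$ be the finite dimensional space of pairs $\xi=(N,X)$, where $N$ is an affine function and $X$ is a Killing field of $g_0$. For a source $F=(F_0,F')$ on $B$ and for $y,w\in\R^n$, define elements of $\cP^*$ by
$$
\langle\cQ(F),\xi\rangle:=\int_B\big(NF_0+F'(X)\big)dy\,,\qquad\langle\pi(y,w),\xi\rangle:=N(y)+w\cdot X(y)\,.
$$
Thus $\cQ(F)$ collects the energy, momentum, center of mass and angular momentum of $F$. Integrating by parts shows that
\begin{equation}\label{ZeroCharge}
\cQ(L_0z)=0\quad\hbox{ for each distribution $z$ with compact support in }B\,.
\end{equation}

\begin{Prop}\label{P-Clump}
Let $0<c<1$ and $0<\eta<1-c$. There exist positive constants $\eps_0,\beta,d,C_0$ with the following property. Let $\ga$ be smooth data on $B$, vacuum outside $B(0,\frac12)$, and assume that
$$
\|\ga-\ga_0\|_{\cX(B)}\le\eps\le\eps_0\,,\qquad|\cQ(\Phi(\ga))-E\pi(0,w)|\le\beta E\,,\qquad E\ge C_0\eps^2
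$$
for some $E>0$ and $|w|\le c$. Then there exist finitely many disjoint balls $B(y_a,d)\subset B$ and smooth vacuum data $\ga'$ on $B\setminus\bigcup_a\{y_a\}$ such that

\noindent
a) $\ga'=\ga$ for $|y|\ge\frac78$;

\noindent
b) $\ga'=\ga_{E_a,w_a}(\cdot-y_a)$ on $B(y_a,d)\setminus\{y_a\}$, where
$$
E_a>0\,,\qquad|w_a-w|<\eta\,,\qquad\Big|\sum_aE_a-E\Big|\le\eta E\,;
$$
c) outside these balls, $\|\ga'-\ga_0\|_{\cZ}\le C_0\eps$.
\end{Prop}

Matching charges by adjusting the parameters of a black hole is the method of \cite{CS,CD}. The condition $E\gg\eps^2$ is the one appearing in the obstruction-free gluing of Czimek and Rodnianski \cite{CR} and of Mao, Oh and Tao \cite{MOT}. In the latter work the missing charges are supplied by several localized gravitational perturbations; here the black holes play this role.

\subsection{The homogenized system}

The next statement shows that the limiting equations are forced by the microscopic model.

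\begin{Prop}\label{P-Hom}
Assume that a sequence of black hole configurations in $U$ converges to $(\ga,f)$, with $\ga$ smooth, and that all the speeds satisfy $|w_i|\le c$ for some $c<1$. Then $(\ga,f)$ solves (\ref{Vlasov}). In particular $\mu\ge|J|_g$ in $U$.
\end{Prop}

\subsection{The approximation theorem}

Our main result goes in the opposite direction.

\begin{Thm}\label{T-Main}
Let $n\ge 3$, and let $\ga$ be a smooth initial data set on $M$. Assume that $(\mu,J)=\Phi(\ga)$ vanishes near $\partial U$, and that
\begin{equation}\label{DEC}
\mu\ge|J|_g\hbox{ in }U\,,\quad\hbox{ with strict inequality at one point at least.}
\end{equation}
Let $f$ be any finite positive measure on $\{(x,v)\in T^*U:\ |v|_g\le 1\}$ satisfying (\ref{Vlasov}). Then there exists a sequence of black hole configurations $\ga_j$ in $U$ which converges to $(\ga,f)$ and satisfies
$$
\ga_j=\ga\quad\hbox{ on }M\setminus U\,.
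$$
\end{Thm}

With $U=M$, the theorem applies to all closed cosmological data satisfying (\ref{DEC}), expanding or not, and produces complete vacuum data. For an isolated system, it says that a star can be replaced with finitely many black holes, without any change in the field outside a neighborhood of the star. Here is one consequence.

\begin{Cor}\label{C-Pen}
Let $(M,\ga)$ be connected, with one asymptotically flat end and a compact, weakly outer trapped boundary. Assume that $(\mu,J)$ has compact support in the interior of $M$, and satisfies (\ref{DEC}) there. Let $\mathcal{A}$ be the infimum of the areas of the hypersurfaces enclosing the boundary. For each $\tau>0$, there exist vacuum data with compact, weakly outer trapped boundary, which coincide with $\ga$ outside a compact set, and for which this infimum is at least $(1-\tau)\mathcal{A}$.
\end{Cor}

The ADM energy and momentum are unchanged. Hence the Penrose inequality for such data reduces to its vacuum case, with possibly disconnected boundary.

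\section{Proofs of Propositions \ref{P-Weak} and \ref{P-Clump}}

Both proofs use Lemmas \ref{L-Lin} and \ref{L-Reg} of the appendix, and the following structure of the constraints. Writing $z^\sharp=(\nabla h,\kappa)$, one deduces from (\ref{DefPhi}) and (\ref{DefPsi}) that
\begin{equation}\label{Struct}
\Psi(z)=\mathcal{B}(h)\nabla z^\sharp+\mathcal{H}(h,z^\sharp)\,.
\end{equation}
Here $\mathcal{B}$ and $\mathcal{H}$ are smooth functions of $x$ and of the values of their arguments at $x$, and $\mathcal{H}$ is a polynomial of degree at most two in $z^\sharp$. The map $z\mapsto\Phi(\ga+z)$ has the same form. In particular, both maps are smooth from a neighborhood of $0$ in $\cX$ to $\cY$. We set $L=D\Psi(0)$. If $\ga=\ga_0$, then $L=L_0$.

\begin{proof}[Proof of Proposition \ref{P-Weak}]
Let $\cK$ and $T$ be given by Lemma \ref{L-Lin}. Pick a nonzero $\zeta\in C^\infty_c(O)$ with $\zeta\ge 0$, and set $\cE=\zeta\cK$, identifying vectors and covectors by means of $g$. No nonzero element of $\cK$ vanishes on an open set, so that the integral pairing between $\cK$ and $\cE$ is nondegenerate. Hence, for each $F\in\cY_U$, there is a unique $e(F)\in\cE$ such that $F-e(F)\in\cK^\perp$. The bounded operator $\tilde TF:=T(F-e(F))$ satisfies $L\tilde TF=F-e(F)$.

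Let $Q(z)=\Psi(z)-\Psi(0)-Lz$. We seek $z_j=\tilde TF$ and $e_j=-e(F)$. The equation to be solved becomes
\begin{equation}\label{FixPt}
F=\mathcal{M}_j(F):=G_j-(\Pi_j-I)e(F)-Q(\tilde TF)\,,\qquad F\in\cY_U\,.
\end{equation}

By (\ref{Struct}), $Q(z)$ is the sum of $(\mathcal{B}(h)-\mathcal{B}(0))\nabla z^\sharp$ and of a smooth function of $(h,z^\sharp)$ vanishing to second order at $0$. Assume that $z$ and $z'$ have norm at most $A$ in $\cX$ and at most $a$ in $\cZ$, where $a$ is small enough for $g+h$ to remain uniformly positive. Then, with $C$ independent of $a$ and $A$,
\begin{equation}\label{QEst}
\begin{aligned}
\|Q(z)-Q(z')\|_{L^p}&\le C\big(a\|z-z'\|_{\cX}+A\|z-z'\|_{\cZ}\big)\,,
\\
\|Q(z)-Q(z')\|_{W^{-1,p}}&\le Ca\|z-z'\|_{\cZ}\,.
\end{aligned}
\end{equation}
The second inequality uses the bounds $\|\phi\nabla\psi\|_{W^{-1,p}}\le C\|\phi\|_{C^1}\|\psi\|_{L^\infty}$ and $\|\mathcal{B}(h)-\mathcal{B}(h')\|_{C^1}\le C\|h-h'\|_{C^1}$.

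Since $A$ will not be small, we change the norm of $\cY_U$. The maps $\tilde T:\cY_U\to\cZ$ and $e$ are compact, and a bounded sequence of $L^p$ that tends to $0$ in $W^{-1,p}$ tends to $0$ weakly in $L^p$. Arguing by contradiction, one finds for each $\theta>0$ a constant $C_\theta$ such that
\begin{equation}\label{Ehrling}
\|\tilde TF\|_{\cZ}+|e(F)|\le\|F\|_\theta:=\theta\|F\|_{L^p}+C_\theta\|F\|_{W^{-1,p}}\,.
\end{equation}
The norm $\|\cdot\|_\theta$ is equivalent to that of $L^p$. By compactness, our assumptions imply that
$$
\omega_j:=\|\tilde TG_j\|_{\cZ}+|e(G_j)|+\|\Pi_j-I\|_{\cE\to W^{-1,p}}\to 0\,,
$$
and they also imply that
$$
A:=\|\tilde T\|_{\cY_U\to\cX}\big(1+\sup_j\|G_j\|_{L^p}\big)+\sup_j\|\Pi_j-I\|_{\cE\to L^p}<\infty\,.
$$

Let $a\le\theta$, and consider the ball $\|F-G_j\|_\theta\le a/2$. If $\omega_j\le a/2$, then $\|\tilde TF\|_{\cX}\le A$ and $\|\tilde TF\|_{\cZ}\le a$ on that ball. By (\ref{QEst}) and (\ref{Ehrling}), the Lipschitz constant of $\mathcal{M}_j$ on the ball, for the norm $\|\cdot\|_\theta$, is at most
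$$
\theta A+C_\theta\omega_j+C(a+\theta A+C_\theta a)\,.
$$
This is less than $\frac12$ if one chooses first $\theta$ small, then $a$ small, and finally $j$ large. Besides, (\ref{QEst}) with $z'=0$ shows that $\|\mathcal{M}_j(G_j)-G_j\|_\theta=O(\omega_j)$. For large $j$, the map $\mathcal{M}_j$ is therefore a contraction of the ball, and (\ref{FixPt}) has a solution $F_j$ with $\|F_j-G_j\|_\theta=O(\omega_j)$.

Thus $z_j$ is bounded in $\cX$, and (\ref{Ehrling}) implies that $z_j\to 0$ in $\cZ$ and $e_j\to 0$. Since $\Psi(z_j)$ is smooth, so is $z_j$ for large $j$, by Lemma \ref{L-Reg}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-Clump}]
By compactness, it is enough to treat the velocities $w$ in a small neighborhood of a given $w_*$ with $|w_*|\le c$.

We first choose the positions and velocities of the holes. Let $\mathcal{C}\subset\cP^*$ be the convex cone generated by the $\pi(y,w')$ with $|y|<\frac14$ and $|w'-w_*|<\eta/2$. We claim that $\pi(0,w_*)$ is interior to $\mathcal{C}$. Otherwise, there would exist a nonzero $(N,X)\in\cP$ such that $N(y)+w'\cdot X(y)\ge 0$ for all such $(y,w')$, with equality at $(0,w_*)$. This function is affine in $y$ and in $w'$ separately, and hence harmonic. By the maximum principle it vanishes identically, so that $N=0$ and $X=0$, a contradiction.

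Consequently there exist finitely many pairs $(y_a,w_a)$ as above such that the $\pi_a:=\pi(y_a,w_a)$ span $\cP^*$ and
$$
\pi(0,w_*)=\sum_a\alpha_a\pi_a\quad\hbox{ with all }\alpha_a>0\,.
$$
These properties persist under small perturbations of the $y_a$, which we may therefore take distinct. Testing against $(N,X)=(1,0)$ gives $\sum_a\alpha_a=1$. Let $R$ be a linear right inverse of the map $\mathbf{E}=(E_a)\mapsto\sum_aE_a\pi_a$, chosen so that $R\pi(0,w_*)=\alpha$.

Fix $d>0$ such that the balls $B(y_a,4d)$ are disjoint and contained in $B(0,\frac12)$, and consider the connected domain
$$
V:=B(0,\tfrac78)\setminus\bigcup_a\overline{B(y_a,d)}\,.
$$
Let $\chi$ be smooth, equal to $0$ for $|y|\le\frac58$ and to $1$ for $|y|\ge\frac34$. Let $\psi\in C^\infty_c(B(0,3d))$ be equal to $1$ on $B(0,2d)$. For small $\mathbf{E}$, with components of either sign, define near $\overline V$
$$
\ga^{\mathbf{E}}:=\ga_0+\chi(\ga-\ga_0)+\sum_a\big(\psi\,(\ga_{E_a,w_a}-\ga_0)\big)(\cdot-y_a)\,.
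$$
These data are vacuum near $\partial V$. We shall solve $\Phi(\ga^{\mathbf{E}}+z)=0$ in $V$, with $z\in\cX_V$. The constants in the estimates below do not depend on $\beta$ or $C_0$.

The source $\Phi(\ga^{\mathbf{0}})$ is supported in $V$ and is $O(\eps)$ in $L^p$. Since
$$
\Phi(\ga)-\Phi(\ga^{\mathbf{0}})=L_0\big((1-\chi)(\ga-\ga_0)\big)+O(\eps^2)\quad\hbox{ in }L^p(B)\,,
$$
it follows from (\ref{ZeroCharge}) that
\begin{equation}\label{SameCharge}
\cQ(\Phi(\ga^{\mathbf{0}}))=\cQ(\Phi(\ga))+O(\eps^2)\,.
\end{equation}
Next set $\lambda_a:=\big(L_0(\psi\sigma_{w_a})-(1,w_a)\delta_0\big)(\cdot-y_a)$. By (\ref{PointSource}) and (\ref{ZeroCharge}), one has $\lambda_a\in C^\infty_c(V)$ and $\cQ(\lambda_a)=-\pi_a$.

Apply Lemma \ref{L-Lin} to $\ga_0$ and $V$, viewing $B$ as a subset of a flat torus. In that case $\cK\subset\cP$, so that $T$ is defined on every $F\in\cY_V$ such that $\cQ(F)=0$. For arbitrary $F\in\cY_V$, we may thus set
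$$
\mathbf{E}(F):=-R\cQ(F)\,,\qquad z(F):=T\Big(F-\sum_aE_a(F)\lambda_a\Big)\,.
$$
This is a bounded right inverse of the map $(z,\mathbf{E})\mapsto L_0z+\sum_aE_a\lambda_a$. At points of size $O(\eps)$, the differential of $(z,\mathbf{E})\mapsto\Phi(\ga^{\mathbf{E}}+z)\in L^p(V)$ differs from this map by $O(\eps)$. Therefore
$$
\Phi\big(\ga^{\mathbf{E}(F)}+z(F)\big)=\Phi(\ga^{\mathbf{0}})+F+\mathcal{R}(F)\quad\hbox{ in }V\,,
$$
where $\mathcal{R}(0)=0$, and $\mathcal{R}$ has Lipschitz constant $O(\eps)$ on the ball of radius $2\|\Phi(\ga^{\mathbf{0}})\|_{L^p}$. For $\eps_0$ small, the contraction principle gives a zero $F=-\Phi(\ga^{\mathbf{0}})+O(\eps^2)$ of the right hand side.

By (\ref{SameCharge}), the corresponding energies are $\mathbf{E}=R\cQ(\Phi(\ga))+O(\eps^2)$. Hence
$$
|\mathbf{E}/E-\alpha|\le C\big(|w-w_*|+\beta+1/C_0\big)\,.
$$
If $|w-w_*|$, $\beta$ and $1/C_0$ are small enough, all the inequalities in b) hold. In particular the $E_a$ are positive, so that $\ga^{\mathbf{E}}$ is defined, and vacuum, on the whole of each punctured ball $B(y_a,d)\setminus\{y_a\}$. The data $\ga':=\ga^{\mathbf{E}}+z$ are vacuum and satisfy a) and b). They satisfy c) after enlarging $C_0$, because $z$ and $\mathbf{E}$ are $O(\eps)$.

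It remains to check that $z$ is smooth. Multiply $\ga^{\mathbf{E}}-\ga_0$ by a fixed cutoff function equal to $1$ near $\overline V$ and with compact support in $B\setminus\bigcup_a\{y_a\}$. This gives a smooth perturbation $z_0$ on the torus, of size $O(\eps)$ in $\cZ$. The source $\Psi(z_0+z)$ vanishes near $\overline V$ and is smooth outside $\overline V$. Thus Lemma \ref{L-Reg} applies.
\end{proof}

\section{Proof of Proposition \ref{P-Hom}}

Let $\psi\in C^\infty_c(B)$ be equal to $1$ near the origin. In the $i$-th cavity, replace $\ga_{E_i,w_i}$ with
$$
\ga_0+\big(1-\psi(y/\rho_i)\big)(\ga_{E_i,w_i}-\ga_0)\,.
$$
For large $j$, this defines smooth data $\ga+z_j$ on $U$, without punctures. Set $\eps_i=E_i\rho_i^{2-n}$. We rescale each cavity to the unit ball and use statements b) and c) in Lemma \ref{L-Sch}. The constants are uniform because $|w_i|\le c$.

By (C1), one has $|h_j|=o(1)$ and $|z_j^\sharp|\le C(1+\eps_i/\rho_i)$ in the $i$-th cavity. The integral of $|z_j^\sharp|^2$ over all the cavities is thus at most
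$$
C\sum_i\rho_i^n+C\max_i\eps_i\sum_iE_i\to 0\,.
$$
Together with (C2), this shows that $h_j\to 0$ uniformly and $z_j^\sharp\to 0$ in $L^2(U)$. We use the form (\ref{Struct}) of $\Phi(\ga+z)$, and integrate its first term by parts against a test function. It follows that
$$
\Phi(\ga+z_j)\to\Phi(\ga)\quad\hbox{ in }\mathcal{D}'(U)\,.
$$

On the other hand, $\Phi(\ga+z_j)$ vanishes in $U$ outside the cavities. In the $i$-th chart it is equal to
$$
E_i\rho_i^{-n}\Big(L_0\big((1-\psi)\sigma_{w_i}\big)(y/\rho_i)+O(\eps_i)\Big)\,.
$$
By (\ref{PointSource}) and (\ref{ZeroCharge}), the smooth source $L_0((1-\psi)\sigma_{w_i})$ has integral $(1,w_i)$. In view of (C1), the pairing of $\Phi(\ga+z_j)$ with a test pair $(N,X)$ is therefore
$$
\sum_iE_i\big(N(x_i)+v_i(X(x_i))+o(1)\big)\,,
$$
where the $o(1)$ is uniform in $i$. By (C3), this tends to the right hand side of (\ref{Vlasov}).\qed

\section{Proof of the approximation theorem}

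\begin{proof}[Proof of Theorem \ref{T-Main}]
Distances, balls and the exponential map always refer to $g$. For small $r>0$, choose a maximal $r$-separated set $\{p_i\}\subset M$. Its Voronoi cells give a measurable partition $\{C_i\}$ of $M$ such that
$$
B(p_i,r/2)\subset C_i\subset\overline{B(p_i,r)}\,.
$$
Limits as $r\to 0$ are taken along a sequence.

\smallskip
\noindent
\textit{Step 1: reduction to finitely many streams.}

We say that smooth data $\hat\ga=(\hat g,\hat k)$ have finitely many streams if
\begin{equation}\label{Streams}
\Phi(\hat\ga)=\sum_{\nu=0}^K(\mu_\nu,J_\nu)\ \hbox{ in }U\,,\qquad(\mu_\nu,J_\nu)\in C^\infty_c(U)\,,\qquad|J_\nu|_{\hat g}\le c\mu_\nu
\end{equation}
for some $c\in(0,1)$, and if $\mu_0>0$ on the closure of some ball $O$. The associated measure is
$$
\hat f:=\sum_{\nu=0}^K\mu_\nu\,d\vol_{\hat g}\otimes\delta_{J_\nu/\mu_\nu}\,.
$$
We claim that such data exist, equal to $\ga$ outside $U$, with $\hat\ga$ arbitrarily close to $\ga$ in $\cZ$ and $\hat f$ arbitrarily close to $f$.

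By (\ref{DEC}), there is a function $\chi\in C^\infty_c(U\cap\{\mu>|J|_g\})$ with values in $[0,1]$ which is equal to $1$ on some ball $O$. Fix $\theta\in(0,1)$ and set aside the stream $\theta\chi\Phi(\ga)$. The rest of the matter is represented by the measure $(1-\theta\chi)f$. By (\ref{Vlasov}), the spatial marginal of this measure has bounded density and compact support in $U$.

Move the part of this measure lying over $C_i$ to the fiber over $p_i$ by parallel transport. Moving the velocities by at most $r$, replace the result with a finite sum $\sum_lm_{il}\delta_{v_{il}}$, where $|v_{il}|_g<1$. Note that $\sum_lm_{il}\le Cr^n$. Extend $v_{il}$ to $B(p_i,r/2)$ by radial parallel transport. Choose $\phi_i\in C^\infty_c(B(p_i,r/2))$ with integral $1$ and with $0\le\phi_i\le Cr^{-n}$.

As $r\to 0$, the measure associated with the streams $m_{il}\phi_i\,(1,v_{il})$ converges to $(1-\theta\chi)f$. The sources
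$$
G_r:=\sum_{i,l}m_{il}\phi_i\,(1,v_{il})-(1-\theta\chi)\mathbf{1}_U\Phi(\ga)\in C^\infty_c(U)
$$
are uniformly bounded, and tend to $0$ in the sense of distributions by (\ref{Vlasov}). Hence $G_r\to 0$ weakly in $L^p$. Proposition \ref{P-Weak} with $\Pi_r=I$ gives a smooth $z_r=(h_r,\kappa_r)$ and a source $e_r$ supported in $O$ such that
$$
\Psi(z_r)=\big(\theta\chi\Phi(\ga)+e_r\big)+\sum_{i,l}m_{il}\phi_i\,(1,v_{il})\quad\hbox{ in }U\,.
$$
Since $e_r\to 0$, for small $r$ the first term has positive density on $\overline O$ and speed bounded away from $1$.

By (\ref{DefPsi}), the data $\hat\ga=\ga+z_r$ satisfy (\ref{Streams}). Their streams are obtained by composing the $1$-forms above with $b_{h_r}$, which does not change the speeds. As $r\to 0$, one has $z_r\to 0$ in $\cZ$ and
$$
\hat f\to(1-\theta\chi)f+\theta\chi\mu\,d\vol_g\otimes\delta_{J/\mu}\,.
$$
Letting $\theta\to 0$ proves the claim.

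\smallskip
\noindent
\textit{Step 2: choice of the parameters.}

Fix $\hat\ga$ as in Step 1 and $\eta\in(0,1-c)$, and let $\eps_0,\beta,d,C_0$ be given by Proposition \ref{P-Clump}.

Let $z$ be small in $\cZ$, let $x\in M$, and let $\iota:\R^n\to T_xM$ be a linear isometry for the metric of $\hat\ga+z$. Denote by $(g_{ij},k_{ij})$ the components of $\hat\ga+z$ in the chart $y\mapsto\exp_x(\iota y)$. For small $s>0$, consider the rescaled data
\begin{equation}\label{Resc}
\ga^{(s)}(y):=\big(g_{ij}(sy),s\,k_{ij}(sy)\big)\,,\qquad y\in B\,.
\end{equation}
The components of $\Phi(\ga^{(s)})$ at $y$ are $s^2$ times those of $\Phi(\hat\ga+z)$ at $sy$. Since $g_{ij}(0)=\delta_{ij}$, one has
\begin{equation}\label{RescEst}
\|\ga^{(s)}-\ga_0\|_{\cX(B)}\le\tfrac12C_1s+C_1s^{2-n/p}\|z\|_{\cX}\,,
\end{equation}
where $C_1$ depends only on $g$ and $\hat\ga$. The last term accounts for $\nabla^2h$ and $\nabla\kappa$; all the other contributions are controlled by the norm of $z$ in $\cZ$.

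We fix a large number $D\ge C_0C_1^2$, which will be the density of the clumps.

\smallskip
\noindent
\textit{Step 3: gathering the matter into clumps.}

In each cell $C_i$, choose $K+1$ disjoint balls with radius $r/(10(K+1))$ and centers $x_{i0},\ldots,x_{iK}$. We only keep the pairs $(i,\nu)$ for which $\mu_\nu(x_{i\nu})>0$. For these, define $s_{i\nu}>0$ by
\begin{equation}\label{Defs}
Ds_{i\nu}^n=\mu_\nu(x_{i\nu})\vol_{\hat g}(C_i)\,.
\end{equation}
Choose a linear $\hat g$-isometry $\iota_{i\nu}:\R^n\to T_{x_{i\nu}}M$, and use the chart $y\mapsto\exp_{x_{i\nu}}(\iota_{i\nu}y)$. Since $s_{i\nu}\le CD^{-1/n}r$, the coordinate balls $\{|y|<2s_{i\nu}\}$ are disjoint if $D$ is large enough, independently of $r$. They lie in $U$ if $r$ is small.

Let $\phi\in C^\infty_c(B(0,\frac14))$ be radial and nonnegative, with integral $1$. For a smooth source $F$, set
$$
\Pi_r^\nu F:=\sum_i\frac{D}{\mu_\nu(x_{i\nu})}\,\phi\Big(\frac y{s_{i\nu}}\Big)F(x_{i\nu})\,,
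$$
where each term is written in its own chart, and $F(x_{i\nu})$ is extended with constant components.

Assume that $|F|\le C\mu_\nu$. Then $\Pi_r^\nu F$ is bounded uniformly in $r$. By (\ref{Defs}), its pairing with a test field is a Riemann sum for the pairing of $F$ with that field, up to an error $O(r)$. Hence $\Pi_r^\nu F\to F$ weakly in $L^p$. This applies to $F=(\mu_\nu,J_\nu)$. When $\nu=0$, it also applies to every $F\in C^\infty_c(O)$.

We now use Proposition \ref{P-Weak} with $\hat\ga$ as background, and with
$$
G_r=\sum_{\nu=0}^K(\Pi_r^\nu-I)(\mu_\nu,J_\nu)\,,\qquad\Pi_r=\Pi_r^0\,.
$$
We obtain smooth data $\hat\ga+z_r$, equal to $\ga$ outside $U$, where $z_r$ is bounded in $\cX$ and tends to $0$ in $\cZ$. In $U$, these data are exactly vacuum outside the balls $\{|y|<s_{i\nu}/4\}$. Since $e_r\to 0$ and $b_{h_r}\to I$ uniformly, one has in each of these balls
\begin{equation}\label{ClumpSource}
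\Phi(\hat\ga+z_r)=D\,\phi(y/s_{i\nu})\big((1,w_{i\nu})+o(1)\big)\,.
\end{equation}
Here $w_{i\nu}$ is the vector of components of $(J_\nu/\mu_\nu)(x_{i\nu})$, so that $|w_{i\nu}|\le c$. The $o(1)$ is uniform in $(i,\nu)$ as $r\to 0$.

\smallskip
\noindent
\textit{Step 4: inserting the black holes.}

Fix $(i,\nu)$, and write $x=x_{i\nu}$ and $s=s_{i\nu}$. Choose $\iota=\iota_{i\nu}+o(1)$ isometric for the metric of $\hat\ga+z_r$ at $x$, and form the rescaled data (\ref{Resc}). If $r$ is small enough, the following holds for all $(i,\nu)$ at once.

The data $\ga^{(s)}$ are vacuum outside $B(0,\frac12)$. Since $p>n$ and $z_r$ is bounded in $\cX$, inequality (\ref{RescEst}) gives
$$
\|\ga^{(s)}-\ga_0\|_{\cX(B)}\le\eps:=C_1s\le\eps_0\,.
$$
Since $\phi$ is radial, (\ref{ClumpSource}) gives
$$
\cQ(\Phi(\ga^{(s)}))=E\big(\pi(0,w_{i\nu})+o(1)\big)\,,\qquad\hbox{ with }E:=Ds^2\ge C_0\eps^2\,.
$$

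Thus Proposition \ref{P-Clump} applies. We replace $\ga^{(s)}$ with the data that it provides, and undo the scaling. Doing so in each of the disjoint balls $B_{i\nu}:=\exp_x(s\iota B)$, we obtain data $\ga_r=(g_r,k_r)$ which are smooth away from finitely many punctures, vacuum in $U$, and equal to $\ga$ outside $U$.

By statement b) in Lemma \ref{L-Sch}, the ball $B_{i\nu}$ contains cavities with radius $ds$ and charts $y\mapsto\exp_x(\iota(sy_a+y))$, whose holes have velocities $w_a$ and energies $s^{n-2}E_a$. These satisfy
\begin{equation}\label{Holes}
\Big|\sum_as^{n-2}E_a-Ds^n\Big|\le\eta Ds^n\,,\qquad|w_a-w_{i\nu}|<\eta\,,\qquad\frac{s^{n-2}E_a}{(ds)^{n-2}}\le\frac{2Ds^2}{d^{n-2}}\,.
\end{equation}
The last quantity tends to $0$ with $r$. In particular, $\ga_r$ is a black hole configuration in $U$ for small $r$.

\smallskip
\noindent
\textit{Step 5: passing to the limit.}

In this step, the constants $C$ may depend on $\hat\ga$ and $\eta$, but not on $D$ or $r$.

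By (\ref{Defs}), one has $\sum s_{i\nu}^n\le C/D$. The same bound holds for the total volume of the $B_{i\nu}$, and for the sum of the $n$-th powers of the radii of the cavities. Since $\exp$ is the exponential map of $g$, the last quantity in (C1) is $O(\|\hat g-g\|_{L^\infty})+o(1)$ as $r\to 0$, with a constant depending only on $g$.

Outside the $B_{i\nu}$, one has $\ga_r-\hat\ga=z_r$, which tends to $0$ in $\cZ$. In $B_{i\nu}$ and outside the cavities, statement c) in Proposition \ref{P-Clump} shows, after undoing the scaling, that
$$
|g_r-\hat g|\le Cs_{i\nu}+o(1)\,,\qquad|\nabla g_r|+|k_r|\le C\,.
$$
On the complement of the cavities we have therefore $g_r\to\hat g$ uniformly, and
$$
\limsup_{r\to 0}\big(\|\nabla(g_r-\hat g)\|_{L^q}+\|k_r-\hat k\|_{L^q}\big)\le CD^{-1/q}\,.
$$

Finally, by (\ref{Defs}), the measures
$$
\sum_{i,\nu}Ds_{i\nu}^n\,\delta_{(x_{i\nu},(J_\nu/\mu_\nu)(x_{i\nu}))}
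$$
are Riemann sums which converge to $\hat f$. All our measures are carried by a fixed compact subset of $T^*M$, on which we metrize weak convergence by the bounded Lipschitz distance. By (\ref{Holes}), the empirical measure of the holes is at distance $O(\eta)+o(1)$ from $\hat f$, with a constant independent of $\eta$ and $D$.

For each $j\ge 1$, choose first $(\hat\ga,\hat f)$ close enough to $(\ga,f)$, then $\eta$ small, then $D$ large, and finally $r$ small. In this way the quantities in (C1), those in (C2) for $q\le j$, and the distance between the measures in (C3) can all be made less than $1/j$. The resulting configurations converge to $(\ga,f)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C-Pen}]
Apply Theorem \ref{T-Main} with $f=\mu\,d\vol_g\otimes\delta_{J/\mu}$, in a connected smooth domain $U$ which contains the support of the matter and is relatively compact in the interior of $M$. Remove from $M$ the regions bounded by the horizons of $\ga_j$. By Lemma \ref{L-Sch}, the new boundary components are marginally trapped.

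One has $g_j\ge(1-o(1))g$ uniformly. This follows from (C2) outside the cavities, and from (C1) and the inequality $g_{E,w}\ge g_0$ inside them. A hypersurface enclosing the new boundary also encloses $\partial M$, so that its area for $g_j$ is at least $(1-o(1))\mathcal{A}$.
\end{proof}

\appendix

\section{Some Lemmas on the Linearized Constraints}

In this appendix $M$ is closed, $\ga$ is smooth and $L=D\Psi(0)$. The principal part of $L$ is
\begin{equation}\label{Princ}
\mathcal{B}(0)\nabla z^\sharp=\Big(\tfrac12\nabla^i\nabla^j(h_{ij}-g_{ij}\tr_gh)\,,\ \nabla^i(\kappa_{ij}-g_{ij}\tr_g\kappa)\Big)\,.
\end{equation}
The remaining terms are linear in $(h,\kappa)$ in the first component, and in $(h,\nabla h)$ in the second one. We use the standard calculus of pseudodifferential operators of type $(1,0)$. In particular, an operator of order $m$ maps $W^{s,p}$ continuously into $W^{s-m,p}$; see chapter XI of \cite{Taylor}.

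\begin{Lem}\label{L-Par}
There is a pseudodifferential operator $S:F\mapsto(h,\kappa)$, whose components have orders $-2$ and $-1$, such that $S\cY_U\subset\cX_U$. On $\cY_U$, each of the maps $F\mapsto\mathcal{B}(0)\nabla(SF)^\sharp$ and $F\mapsto LSF$ is the sum of the identity and of an operator of order $-1$.
\end{Lem}

\begin{proof}
We use a truncated form of the kernels of Mao and Tao \cite{MT}. Let $\omega$ be a smooth function on $\mathbf{S}^{n-1}$ with integral $1$, supported in $\{y^n>0\}$. Let $\vartheta\in C^\infty_c(\R^n)$ be equal to $1$ near $0$, and set
$$
K^{ij}(y):=\vartheta(y)\,\omega\Big(\frac y{|y|}\Big)\frac{y^iy^j}{|y|^n}\,.
$$
Near the origin, $\partial_jK^{ij}=\omega\,y^i|y|^{-n}$. Hence $\partial_i\partial_jK^{ij}-\delta_0\in C^\infty_c(\R^n)$. The kernel $K^{ij}$ has compact support, is smooth away from $0$, and is homogeneous of degree $2-n$ near $0$. Its Fourier transform is therefore a symbol of order $-2$.

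Cover $\overline U$ with finitely many charts, each of which either lies in $U$ or maps $U$ locally onto $\{y^n>0\}$. Choose a subordinate partition of unity near $\overline U$. Let $(F_0,F^j)$ be the part of $F$ assigned to one of these charts, the index being raised with $g$, and set
$$
H^{ij}:=2K^{ij}*F_0\,,\qquad P^{ij}:=\partial_lK^{li}*F^j+\partial_lK^{lj}*F^i-\partial_lK^{ij}*F^l\,.
$$
These tensors are symmetric. Up to smoothing operators, one has $\frac12\partial_i\partial_jH^{ij}=F_0$ and $\partial_iP^{ij}=F^j$.

If the support of $\vartheta$ is small enough, $H$ and $P$ are supported in the chart. If moreover $F\in\cY_U$, they vanish outside $\overline U$, because $K$ is supported in $\{y^n\ge 0\}$. Sum over the charts, lower the indices, and define
$$
SF:=\Big(H-\frac{\tr_gH}{n-1}\,g\,,\ P-\frac{\tr_gP}{n-1}\,g\Big)\,.
$$
Then $h-(\tr_gh)g=H$ and $\kappa-(\tr_g\kappa)g=P$. The conclusion follows from (\ref{Princ}), since the Christoffel symbols and the lower order terms of $L$ only contribute operators of order at most $-1$.
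\end{proof}

\begin{Lem}\label{L-Lin}
There exist a finite dimensional space $\cK\subset L^{p'}(U)$ of smooth pairs $\xi=(N,X)$, with annihilator $\cK^\perp\subset\cY_U$, and a bounded operator $T:\cK^\perp\to\cX_U$, such that

\noindent
a) $LT=I$, and the range of $T$ is contained in $S\cY_U+C^\infty_c(U)$;

\noindent
b) an element of $\cK$ vanishing on a nonempty open set is zero;

\noindent
c) if $U\subset\R^n$ and $\ga=\ga_0$, then $\cK\subset\cP$.
\end{Lem}

\begin{proof}
By Lemma \ref{L-Par}, $LS$ is a compact perturbation of the identity on $\cY_U$. Hence the space $\mathcal{I}:=LS\cY_U+LC^\infty_c(U)$ is closed and of finite codimension in $\cY_U$. Let $\cK$ be its annihilator in $L^{p'}(U)$, so that $\mathcal{I}=\cK^\perp$. Choose a finite dimensional space $W\subset C^\infty_c(U)$ such that $\mathcal{I}=LS\cY_U+LW$. The map $(F,z)\mapsto L(SF+z)$ from $\cY_U\times W$ onto $\mathcal{I}$ has a finite dimensional kernel, and therefore a bounded right inverse. This proves a).

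Each $\xi\in\cK$ solves $L^*\xi=0$ in $\mathcal{D}'(U)$. By the form of $L$, this system expresses $\nabla_i\nabla_jN-g_{ij}\Delta N$ linearly in terms of $(N,X,\nabla X)$, and $\nabla_{(i}X_{j)}-g_{ij}\Div X$ linearly in terms of $N$. Taking traces, one sees that the same is true of $\nabla^2N$ and of $\nabla_{(i}X_{j)}$. As for Killing fields, $\nabla^2X$ is a combination of first derivatives of $\nabla_{(i}X_{j)}$ and of curvature terms linear in $X$.

Thus $\Xi=(N,\nabla N,X,\nabla X)$ solves a linear system $\nabla\Xi=\mathbf{A}\Xi$ with smooth coefficients. It follows that $\Xi$ is smooth, and that it solves a linear ordinary differential equation along each curve. Since $U$ is connected, this proves b). If $\ga=\ga_0$, the equations are $\nabla^2N=0$ and $\nabla_{(i}X_{j)}=0$, which gives c).
\end{proof}

\begin{Lem}\label{L-Reg}
There exists $\eps_*>0$ with the following property. If $z=(h,\kappa)$ belongs to $S\cY_U+C^\infty(M)$, if $\|h\|_{C^1}\le\eps_*$, and if $\Psi(z)$ is smooth, then $z$ is smooth.
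\end{Lem}

\begin{proof}
Write $z=SF+z_0$, with $F\in\cY_U$ and $z_0$ smooth. Set $\mathbf{a}=\mathcal{B}(h)-\mathcal{B}(0)$, and let $\mathbf{P}$ be the operator $F\mapsto\nabla(SF)^\sharp$, which has order $0$. Since $\|\mathbf{a}\|_{C^1}\le C\eps_*$, the operator $I+\mathbf{aP}$ is invertible both on $L^p(M)$ and on $W^{1,p}(M)$ if $\eps_*$ is small.

Assume that $F\in W^{s,p}(M)$ for some integer $s\ge 0$. Then $h$ and $\mathbf{a}$ belong to $W^{s+2,p}$, while $z^\sharp$ and $\mathcal{H}(h,z^\sharp)$ belong to the algebra $W^{s+1,p}$. By (\ref{Struct}) and Lemma \ref{L-Par},
$$
(I+\mathbf{aP})F\in W^{s+1,p}\,.
$$
Let $Z$ be a product of $s$ covariant derivatives along smooth vector fields. The commutator $[Z,\mathbf{aP}]F$ is a sum of products of two factors. The first factor is a derivative of $\mathbf{a}$ of order at most $s$, which is of class $C^1$. The second one is an operator of order at most $s-1$ applied to $F$, which belongs to $W^{1,p}$.

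Hence $(I+\mathbf{aP})ZF\in W^{1,p}$. Since $ZF\in L^p$, the invertibility on both spaces implies that $ZF\in W^{1,p}$. Thus $F\in W^{s+1,p}(M)$. By induction $F$ is smooth, and so is $z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BSA}
T. Benko, I. Stavrov Allen: \textit{Brill--Lindquist--Riemann sums and their limits}. Preprint.

\bibitem{BCDKR}
E. Bentivegna, T. Clifton, J. Durk, M. Korzy\'nski, K. Rosquist: \textit{Black-hole lattices as cosmological models}. Class. Quantum Grav. \textbf{35} (2018), 175004.

\bibitem{BL}
D. Brill, R. Lindquist: \textit{Interaction energy in geometrostatics}. Phys. Rev. \textbf{131} (1963), 471--476.

\bibitem{Burnett}
G. Burnett: \textit{The high-frequency limit in general relativity}. J. Math. Phys. \textbf{30} (1989), 90--96.

\bibitem{CCI}
P. Chru\'sciel, J. Corvino, J. Isenberg: \textit{Construction of $N$-body initial data sets in general relativity}. Comm. Math. Phys. \textbf{304} (2011), 637--647.

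\bibitem{CD}
P. Chru\'sciel, E. Delay: \textit{On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications}. M\'em. Soc. Math. Fr. \textbf{94} (2003).

\bibitem{CM}
D. Cioranescu, F. Murat: \textit{Un terme \'etrange venu d'ailleurs}. Coll\`ege de France Seminar vol. 2, Res. Notes in Math. \textbf{60}, 98--138. Pitman, Boston, 1982.

\bibitem{CH}
J. Corvino, L.-H. Huang: \textit{Localized deformation for initial data sets with the dominant energy condition}. Calc. Var. Partial Differential Equations \textbf{59} (2020), no. 42.

\bibitem{CS}
J. Corvino, R. Schoen: \textit{On the asymptotics for the vacuum Einstein constraint equations}. J. Differential Geom. \textbf{73} (2006), 185--217.

\bibitem{CR}
S. Czimek, I. Rodnianski: \textit{Obstruction-free gluing for the Einstein equations}. arXiv:2210.09663.

\bibitem{ES}
A. Einstein, E. Straus: \textit{The influence of the expansion of space on the gravitation fields surrounding the individual stars}. Rev. Mod. Phys. \textbf{17} (1945), 120--124.

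\bibitem{Hintz}
P. Hintz: \textit{Gluing small black holes into initial data sets}. Comm. Math. Phys. \textbf{405} (2024).

\bibitem{HL}
C. Huneau, J. Luk: \textit{High-frequency solutions to the Einstein equations}. Class. Quantum Grav. \textbf{41} (2024), 143002.

\bibitem{Kor}
M. Korzy\'nski: \textit{Backreaction and continuum limit in a closed universe filled with black holes}. Class. Quantum Grav. \textbf{31} (2014), 085002.

\bibitem{LW}
R. Lindquist, J. Wheeler: \textit{Dynamics of a lattice universe by the Schwarzschild-cell method}. Rev. Mod. Phys. \textbf{29} (1957), 432--443.

\bibitem{MOT}
Y. Mao, S.-J. Oh, Z. Tao: \textit{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties}. arXiv:2308.13031.

\bibitem{MT}
Y. Mao, Z. Tao: \textit{Localized initial data for Einstein equations}. arXiv:2210.09437.

\bibitem{Taylor}
M. Taylor: \textit{Pseudodifferential Operators}. Princeton University Press, 1981.

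\bibitem{Touati}
A. Touati: \textit{High-frequency solutions to the constraint equations}. Comm. Math. Phys. \textbf{402} (2023), 97--140.

\bibitem{YANT}
C.-M. Yoo, H. Abe, K. Nakao, Y. Takamori: \textit{Black hole universe: construction and analysis of initial data}. Phys. Rev. D \textbf{86} (2012), 044027.

\end{thebibliography}

\end{document}
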